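\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\px}{\partial_x}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Dc}{\mathfrak{D}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\ub}{\mathbf{u}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Euler fronts in a channel]{Asymptotic stability of an Euler vorticity front in a channel}
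\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the flat vorticity front of the shear flow $(|y|,0)$ is asymptotically stable for the two-dimensional Euler equations in the channel $\R\times(-1,1)$. Every small, localized, area-preserving displacement of the front with radius of analyticity greater than $2$ remains an analytic graph for all time. Its slope and curvature decay like $t^{-1/2}$, and it undergoes modified scattering. In particular, these fronts never overturn or filament. The dispersion comes from the walls and is exponentially weak at high frequencies. We control those frequencies by a normal form for the complex characteristics of the front.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The vorticity $\theta$ of an ideal incompressible fluid in the channel $\R\times(-1,1)$ satisfies
\begin{equation}\label{euler}
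\theta_t+\ub\cdot\nabla\theta=0,\qquad \ub=(-\psi_y,\psi_x),\qquad \Delta\psi=\theta,
\end{equation}
where the stream function $\psi$ is constant on each wall. A piecewise-constant vorticity stays piecewise constant, and the flow is then determined by the curves across which $\theta$ jumps. These curves are patch boundaries if they are closed and fronts if they extend to infinity.

Bounded vorticities give unique global weak solutions \cite{Yud63}, and smooth patch boundaries stay smooth \cite{BC93,Che93}. These theorems give no uniform control of the geometry. The curvature can grow at a double exponential rate in a domain with boundary \cite{KL18}, and the perimeter can grow without bound \cite{DEJ23}. Computations in the plane and on the sphere indicate that even very shallow waves on a vorticity interface steepen, overturn and shed filaments \cite{Dri88,DCG24}. For a front in the plane, all linear waves have the same frequency and do not disperse. The resulting cubic dynamics is derived in \cite{BH10} and justified in \cite{HMSZ20}, for amplitude $\ve$, on times of order $\ve^{-2}$.

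Fronts in more singular active scalar equations do disperse. Small localized fronts are global and decay for the surface quasi-geostrophic equation and its generalizations \cite{AA23,CGI19,HSZ18,HSZ20}, and the same holds for the quasi-geostrophic shallow-water equation \cite{YZ22}. All of these global results exclude the Euler equations.

For Euler interfaces near a wall, the computations of Pullin \cite{Pul81} and of Stern and Pratt \cite{SP85} suggest that breaking occurs only above a threshold. Uniform bounds for all time are known for special patches, such as relative equilibria and the quasi-periodic solutions of \cite{BHM23,HR22}; the second of these works uses the effect of a wall on the linear frequencies. Asymptotic stability is known for Gevrey perturbations of monotone shear flows that are periodic in $x$ \cite{BM15,IJ23,MZ20}, where the vorticity mixes. In the infinite channel, Guo and Luo \cite{GL26} prove that $L^\infty$-small vorticity perturbations of a class of $C^2$ shear flows without interior stagnation tend to zero on compact sets. None of these stability theorems covers a background with a vorticity jump. To our knowledge, it has remained open whether any steady Euler flow has a neighborhood of interface perturbations that all avoid filamentation for all time.

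This paper gives such a flow. We consider
\begin{equation}\label{ansatz}
\theta(x,y,t)=-\sgn\big(y-\vp(x,t)\big),\qquad \psi|_{y=\pm1}=\mp\tfrac12,
\end{equation}
which is the shear flow $\ub=(|y|,0)$ when $\vp=0$. As we show in Appendix~\ref{app}, the displacement $\vp$ solves
\begin{equation}\label{front}
\vp_t+i\omega(D)\vp=\px N(\vp),\qquad \omega(\xi)=\tanh\xi,\qquad D=-i\px,
\end{equation}
where, with $\Delta_z^\pm\vp(x)=\vp(x)\pm\vp(x-z)$,
\begin{gather}
N(\vp)=-\frac{\vp^3}{6}-\frac1{2\pi}\int_\R\big[E_-(z,\Delta_z^-\vp)+E_+(z,\Delta_z^+\vp)\big]\dd z,
\qquad E_\pm(z,s)=\int_0^s\ell_\pm(z,r)\dd r,\label{defN}\\
\ell_-(z,s)=\log\Big(1+\frac{\sin^2(\pi s/4)}{\sinh^2(\pi z/4)}\Big),\qquad
\ell_+(z,s)=\log\Big(1-\frac{\sin^2(\pi s/4)}{\cosh^2(\pi z/4)}\Big).\notag
\end{gather}
Theorem~\ref{main} states that small, localized data with zero mean and radius of analyticity greater than $2$ give global solutions of \eqref{front}. The radius of analyticity stays greater than $2$, the front converges to the flat one uniformly with all its derivatives, and the velocity converges uniformly to the shear flow.

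The following heuristic explains why we work with analytic data. A packet of frequency $k$ and amplitude $a$ needs a time of order $e^{2k}$ to disperse, whereas the cubic terms act in a time of order $(ak)^{-2}$. Dispersion can therefore dominate only if the amplitudes decay exponentially in $k$. We do not claim that the radius $2$ is optimal. The zero-mean condition says that the perturbation does not change the area on either side of the front. We do not treat nonzero mean, for which the modified KdV limit of \eqref{front} suggests the slower decay $t^{-1/3}$ (see \cite{HN99}).

On the real line, we combine a multilinear expansion, a vector field estimate and modified scattering, as is done for other fronts in \cite{CGI19,HSZ18,HSZ20}. Equation \eqref{front} has no scaling symmetry, so we use two techniques of Ifrim and Tataru \cite{IT22}: a cubic correction of the vector field and testing by wave packets.

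The main new step is to keep the radius of analyticity bounded below. Even a quadratic coefficient with the optimal decay $\ve^2/t$ would cost $\ve^2\log t$ of radius in a Cauchy--Kovalevskaya estimate. Moreover, near the edge of its strip the solution is not known to decay at all. We show that there the complexified front is carried by a holomorphic vector field on $\mathbb{C}^2$. This field is a perturbation of the rotation $\dot y=-iy$, and its coefficients depend only on values of $\vp$ near the real axis, which do decay. Two normal form steps, in the sense of Poincar\'e and of Shatah \cite{Sha85}, reduce the nonlinear terms to a real, slowly varying drift and integrable errors. Since the transformation acts on points of $\mathbb{C}^2$, the nonlinear terms remain of first order.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:structure} gives the real and complex forms of the nonlinearity, and Section~\ref{sec:local} treats local solutions. The main theorem is stated in Section~\ref{sec:global} and reduced there to five lemmas, which are proved in Sections~\ref{sec:disp}--\ref{sec:analytic}.

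\section{Preliminaries}\label{sec:prelim}

\subsection{Analytic norms}
We write $u(x)=\int\hat u(\xi)e^{ix\xi}\dd\xi$, $\jb{x}=(1+x^2)^{1/2}$ and $k_+=\max(k,0)$. Fix a smooth even function $\chi\colon\R\to[0,1]$, supported in $[-3/4,3/4]$ and equal to $1$ on $[-1/4,1/4]$, with $\sum_{k\in\Z}\chi(\xi-k)=1$. Then $\int\chi=1$. Let
\[
P_k=\chi(D-k),\qquad \|u\|_\rho=\sum_{k\in\Z}e^{\rho|k|}\|P_ku\|_{L^2},\qquad 0\le\rho\le3 .
\]
We have $\|P_ku\|_{L^\infty}\lesssim\|P_ku\|_{L^2}$, and $P_l(P_ju\,P_kv)=0$ if $|l-j-k|>2$. Hence $\|uv\|_\rho\lesssim\|u\|_\rho\|v\|_\rho$.

The \emph{depth} of $x\in\mathbb{C}$ is $-\Im x$, and $S[h_1,h_2]$ is the strip of points whose depth lies in $[h_1,h_2]$. All depths below lie in $[-3,3]$. For a strip $S$, the norm of $L^p(S)$ is the supremum of the $L^p$-norms on its horizontal lines. If $u\in L^p(S)$ is holomorphic, we apply $P_k$ on any such line and obtain an entire function. Its norm on the real line satisfies
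\begin{equation}\label{depth}
e^{hk}\|P_ku\|_{L^p}\approx\|P_ku(\cdot-ih)\|_{L^p}\lesssim\|u\|_{L^p(S)}
\end{equation}
for each depth $h$ in $S$. We use this notation even if $S$ does not contain $\R$.

\subsection{Multipliers and changes of variables}
For $m\le3$, let
\[
M_s(u_1,\dots,u_m)=\int s(\eta)\,\hat u_1(\eta_1)\cdots\hat u_m(\eta_m)\,e^{ix(\eta_1+\dots+\eta_m)}\dd\eta .
\]
We say that $s$ has \emph{size} $B$ on the block $(j_1,\dots,j_m)\in\Z^m$ if its derivatives of order at most $4$ are $O(B)$ on $\prod[j_i-1,j_i+1]$. We then call $Be^{h(j_1+\dots+j_m)}$ the \emph{weight} of the block at depth $h$. The localized symbol has a kernel with $L^1$-norm $O(B)$, so
\begin{equation}\label{block}
\|M_s(P_{j_1}u_1,\dots,P_{j_m}u_m)(\cdot-ih)\|_{L^p}\lesssim Be^{h(j_1+\dots+j_m)}\prod\|P_{j_i}u_i\|_{L^{p_i}},\qquad \sum\frac1{p_i}=\frac1p .
\end{equation}

Throughout the paper, $A$ denotes an absolute constant that may change from line to line. It appears only in exponents.

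\begin{lemma}\label{graph}
Let $0<d\le1$, and let $v,a,b$ be holomorphic on $S=S[h_1,h_2]$ with $\|a\|_{L^\infty(S)}\le d/4$. Then $u(x+a(x))=v(x)+b(x)$ defines a holomorphic function $u$ on $S'=S[h_1+4d,h_2-4d]$. With the norms on the right taken on $S$,
\begin{align}
\|u-v\|_{L^2(S')}&\lesssim d^{-A}\big(\|b\|_{L^2}+\|a\|_{L^\infty}\|v\|_{L^2}\big),\label{graph1}\\
\|u-v-(b-av_x)\|_{L^2(S')}&\lesssim d^{-A}\|a\|_{L^\infty}\big(\|b\|_{L^2}+\|a\|_{L^2}\|v\|_{L^\infty}\big).\label{graph2}
\end{align}
\end{lemma}

\begin{proof}
We have $|a_x|\le1/4$ at distance at least $d$ from $\partial S$. For $X\in S'$, the contraction principle gives a unique solution of $x+a(x)=X$, and it is holomorphic in $X$. Then
\[
(u-v)(X)=b(x)-[v(x+a)-v(x)]=(b-av_x)(X)+O\big(|a|\sup|(b-av_x)_x|+|a|^2\sup|v_{xx}|\big),
\]
with suprema over the disc of radius $d$ about $X$. By Cauchy's formula, such a local supremum of a holomorphic $F$, or of its first two derivatives, has $L^p(S')$-norm $O(d^{-A}\|F\|_{L^p(S)})$. The two equalities give the two estimates.
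\end{proof}

\section{Structure of the equation}\label{sec:structure}

\subsection{Multilinear expansion}
For real $z$, the functions $\ell_\pm(z,s)$ are holomorphic in $s$ and $O(e^{-|z|})$ on the discs $|s|\le\frac12\min(|z|,1)$ for $\ell_-$ and $|s|\le\frac12$ for $\ell_+$. Therefore $E_\pm=\sum e_n^\pm(z)s^n$, summed over odd $n\ge3$, with
\[
|e_n^-(z)|\lesssim2^n\min(|z|,1)^{1-n}e^{-|z|},\qquad |e_n^+(z)|\lesssim2^ne^{-|z|}.
\]
This gives $N=\sum N_n(\vp,\dots,\vp)$ with symmetric $n$-linear operators $N_n$. For $|z|\le1$, write $n-1$ of the differences as $\Delta^-_zu=z\int_0^1u_x(x-rz)\dd r$. Then $N_n(u_1,\dots,u_n)$ is an integral of products of translates of the $u_i$ or $\px u_i$, against a measure of mass at most $C^n$ with exponential tails. Any one chosen factor can be left undifferentiated. Consequently,
\begin{align}
\|N_n(u_1,\dots,u_n)\|_{W^{j,p}}&\le C_j^n\prod\|u_i\|_{W^{j+1,p_i}},\qquad\sum1/p_i=1/p,\label{Nn}\\
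\|N_n(u_1,\dots,u_n)\|_\rho+\|\px N_n(u_1,\dots,u_n)\|_\rho&\le C^n\prod\big(\|u_i\|_\rho+\|\px u_i\|_\rho\big).\label{Nrho}
\end{align}
The derivative of $N$ is
\begin{equation}\label{Nprime}
N'(\vp)v=-\tfrac12\vp^2v-\frac1{2\pi}\sum_\pm\int_\R\ell_\pm(z,\Delta^\pm_z\vp)\,\Delta_z^\pm v\dd z .
\end{equation}
If $\|\vp\|_{W^{1,\infty}}$ is small, $|w'|\le1$ and $2/p_1+1/p_2=1/2$, the same representation gives
\begin{equation}\label{Nprimeest}
\begin{split}
\|N'(\vp)v\|_{L^2}+\|[w,N'(\vp)]v\|_{L^2}&\lesssim\|\vp\|_{W^{1,p_1}}^2\|v\|_{L^{p_2}},\\
\|(N'-N_3')(\vp)v\|_{L^2}&\lesssim\|\vp\|^4_{W^{1,10}}\|v\|_{L^{10}} .
\end{split}
\end{equation}

\subsection{The nonlinearity on complex lines}
The next proposition expresses $N(\vp)(x)$ through the single value $\vp(x)$ and the values of $\vp$ at a smaller depth. The expression vanishes when the latter values vanish.

\begin{proposition}\label{complex}
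For each $0<h_*<2$ there is $y_0>0$ with the following property. If $\vp$ is holomorphic on $S[h-h_*,h]$ and $|\vp|+|\vp_x|\le y_0$ there, then $N(\vp)(x)=\Nc(x,\vp(x))$ at depth $h$, where
\begin{equation}\label{defNc}
\Nc(x,y)=-\frac1{2\pi}\sum_\pm\int_{\Im z=-h_*}\big[E_\pm(z,y\pm\vp(x-z))-E_\pm(z,y)\big]\dd z,\qquad|y|\le y_0 .
\end{equation}
The part of $\Nc$ of degree $m\ge1$ in $\vp$ is
\begin{equation}\label{Ncm}
\Nc_m=\frac{1+(-1)^me^{-2D}}{m!}\,\partial_y^{m-1}\Big[\frac{\cosh yD-1}{D\sinh2D}\Big](\vp^m).
\end{equation}
\end{proposition}

\begin{proof}
The coefficient $e_n^+$ is holomorphic in $|\Im z|<2$. In that strip, $e_n^-$ has only a pole of order $n-1$ at $0$, which is cancelled by $(\Delta_z^-\vp)^n$. We can therefore move the contour in each $N_n$ to $\Im z=-h_*$, where the series converges for small $y_0$.

The classical integral
\begin{equation}\label{classical}
\int_\R\frac{\sin a}{\cosh z+\cos a}\,e^{-iz\xi}\dd z=2\pi\frac{\sinh a\xi}{\sinh\pi\xi},\qquad|a|<\pi,
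\end{equation}
applied to $\partial_s\ell_+$, gives
\[
\int\ell_+(z,s)e^{-iz\xi}\dd z=-2\pi\,\frac{\cosh s\xi-1}{\xi\sinh2\xi}.
\]
For small $s$ this holds on both lines $\Im z=-h_*$ and $\Im z=2-h_*$. Since $\ell_-(z,s)=\ell_+(z+2i,s)$, the corresponding integral of $\ell_-$ over $\Im z=-h_*$ is $e^{-2\xi}$ times the same expression. Taking $\xi=0$ gives $\sum_\pm\int_{\Im z=-h_*}E_\pm(z,y)\dd z=-\pi y^3/3$. This accounts for the local term in \eqref{defN} and proves \eqref{defNc}. Taylor expansion in $\vp(x-z)$ gives \eqref{Ncm}.
\end{proof}

Let $q(\xi)=1-\omega(\xi)=e^{-\xi}/\cosh\xi$. The first three terms are
\begin{equation}\label{Nc123}
\Nc_1=\frac{\cosh yD-1}{D}q(D)\vp,\qquad
\Nc_2=\frac{e^{-D}\sinh yD}{2\sinh D}(\vp^2),\qquad
\Nc_3=\frac{D\cosh yD}{6}q(D)(\vp^3).
\end{equation}
Setting $y=\vp(x)$ and collecting the cubic terms, we find that $N_3$ has the symbol
\begin{equation}\label{symbol}
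\nf(\xi_1,\xi_2,\xi_3)=\frac16\Big[\sum_{i<j}(\xi_i+\xi_j)\coth(\xi_i+\xi_j)-\sum_j\xi_j\tanh\xi_j-\xi\tanh\xi\Big],\qquad\xi=\xi_1+\xi_2+\xi_3 .
\end{equation}
The addition formulas give
\[
\Phi:=\sum_j\omega(\xi_j)-\omega(\xi)=\frac{\sinh(\xi_1+\xi_2)\sinh(\xi_1+\xi_3)\sinh(\xi_2+\xi_3)}{\cosh\xi_1\cosh\xi_2\cosh\xi_3\cosh\xi}.
\]
Applying $\sum\xi_j\partial_{\xi_j}$ to both sides, we obtain
\begin{equation}\label{division}
\sum_j\xi_j\omega'(\xi_j)-\xi\omega'(\xi)=6\,\nf\,\Phi .
\end{equation}

\section{Local solutions and energy estimates}\label{sec:local}

\begin{lemma}\label{local}
Let $0<\rho'<\rho\le3$. There is $C$ such that, if $\|\vp(t_0)\|_\rho\le\ve\le1/C$, then \eqref{front} has a unique solution on $[t_0,t_0+1/(C\ve^2)]$ that is continuous in $\|\cdot\|_{\rho'}$ and satisfies $\|\vp(t)\|_{\rho'}\le C\ve$.
\end{lemma}

\begin{proof}
We use the abstract Cauchy--Kovalevskaya theorem \cite{Nis77} in the following form. In a Banach scale $(X_a)$, let $F(t,\cdot)$ be continuous in $t$, vanish at $0$, and be Lipschitz from the ball of radius $r$ in $X_a$ to $X_b$ with constant $M/(a-b)$ for all $b<a$. Then data of norm at most $r/2$ in $X_a$ give a unique solution of $\dot f=F(t,f)$, which stays in the ball of $X_b$ for a time $\gtrsim(a-b)/M$. By \eqref{Nrho}, this applies to $f=e^{it\omega(D)}\vp$ with the norms $\|f\|_a+\|f_x\|_a$, $\rho'\le a\le(\rho+\rho')/2$, and with $r\approx\ve$, $M\approx\ve^2$.
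\end{proof}

\begin{lemma}\label{energy}
Let $\vp$ be a small real solution as above, and let $Z$ be a smooth real $L^2$-solution of $Z_t+i\omega(D)Z=N'(\vp)Z_x+F$. Then
\begin{equation}\label{energyest}
\|Z(t)\|_{L^2}\le\|Z(0)\|_{L^2}+\int_0^t\Big[C\big(\|\vp\vp_x\|_{L^\infty}+\|\vp_x\|^2_{W^{1,\infty}}\big)\|Z\|_{L^2}+\|F\|_{L^2}\Big]\dd\tau .
\end{equation}
If $x\vp(0)\in L^2$, then $x\vp$ is continuous in $L^2$, and \eqref{energyest} also holds when $Z-x\vp$ is smooth.
\end{lemma}

\begin{proof}
Symmetrizing \eqref{Nprime} and integrating by parts in $x$, we get
\[
\int ZN'(\vp)Z_x\dd x=\frac12\int\vp\vp_xZ^2\dd x+\frac1{8\pi}\sum_\pm\iint\px\big[\ell_\pm(z,\Delta^\pm_z\vp)\big](\Delta_z^\pm Z)^2\dd x\dd z .
\]
Here $|\px\ell_-|\lesssim e^{-|z|}\|\vp_x\|_{L^\infty}\|\vp_{xx}\|_{L^\infty}$ and $|\px\ell_+|\lesssim e^{-|z|}|\Delta_z^+\vp||\Delta_z^+\vp_x|$. Since $|\vp(x)\vp_x(x')|\le\|\vp\vp_x\|_{L^\infty}+|x-x'|\|\vp_x\|_{L^\infty}^2$, we obtain \eqref{energyest}.

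For $w=m\arctan(x/m)$, the function $w\vp$ solves the same linear equation with
\[
F=i[\omega(D),w]\vp+[w,N'(\vp)]\vp_x-N'(\vp)(w'\vp).
\]
The kernel of $\omega(D)$ is a multiple of $\mathrm{p.v.}\,1/\sinh(\pi x/2)$, so $F$ converges boundedly in $L^2$ as $m\to\infty$. By \eqref{energyest}, $w\vp$ converges in $L^2$ locally uniformly in time. This gives the last assertions.
\end{proof}

\section{Global solution for small analytic data}\label{sec:global}

\begin{theorem}[Main theorem]\label{main}
Let $\rho_0>2$ and $\delta_0>0$. There exist $R\in(2,\rho_0)$ and $\ve_0>0$ such that the following holds. If $\vp_0$ is real and
\[
\int_\R\vp_0\dd x=0,\qquad\|e^{\rho_0|D|}\vp_0\|_{L^2}+\|x\vp_0\|_{L^2}\le\ve\le\ve_0,
\]
then the Euler solution with initial vorticity $-\sgn(y-\vp_0(x))$ has the form \eqref{ansatz} for all $t\ge0$, and
\[
\|e^{R|D|}\vp(t)\|_{L^2}\lesssim\ve,\qquad
\|\vp(t)\|_{L^\infty}\lesssim\ve\jb t^{-1/2+\delta_0},\qquad
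\|\px^j\vp(t)\|_{L^\infty}\lesssim_j\ve\jb t^{-1/2}\quad(j\ge1).
\]
Moreover, there is $W\in L^2\cap L^\infty$ such that
\begin{equation}\label{scatter}
\lim_{t\to\infty}\big\|e^{it\omega}\hat\vp(t)-We^{i\cf|W|^2\log t}\big\|_{L^2}=0,\qquad
\cf(\xi)=\frac{2\pi\xi\,(1+\xi\coth2\xi-2\xi\tanh\xi)}{|\omega''(\xi)|}.
\end{equation}
\end{theorem}

In particular, the curvature of the front is $O(\ve\jb t^{-1/2})$, and its excess length $\int(\sqrt{1+\vp_x^2}-1)\dd x$ is $O(\ve^2)$ for all time. By \eqref{velocity}, $\ub$ converges uniformly to $(|y|,0)$.

We choose the parameters in the following order. First, $\nu>0$ is a small absolute constant. Next, $0<\sigma<(\rho_0-2)/2$ is small compared with $\nu$, so that $A\nu<1/100$ and $A\sigma<\nu/100$ for all the constants $A$ that occur below. We set
\[
R=2+\sigma,\qquad\mu=\frac{\sigma}{1000},\qquad c=\frac{\sigma^2}{10},\qquad\delta=\min\Big(\frac{\sigma^2}{100},\frac{\delta_0}2\Big).
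\]
Implicit constants may depend on these parameters. Finally, $\ve_1=K\ve$, where $K$ is large and then $\ve_0$ is so small that $\ve_1$ is small. Implicit constants do not depend on $K$. We write
\[
f=e^{it\omega(D)}\vp,\qquad L=x-t\omega'(D),\qquad\|L\vp\|_{L^2}=\|xf\|_{L^2}.
\]
Since $N(\vp)\in L^1$, equation \eqref{front} preserves the condition $\hat f(0,t)=0$.

\begin{proposition}[Bootstrap]\label{bootstrap}
Let $\vp$ solve \eqref{front} on $[0,T_*]$ with data as in Theorem~\ref{main}. Suppose that
\begin{equation}\label{boot}
\|\vp(t)\|_R\le\ve_1,\qquad\|L\vp(t)\|_{L^2}\le\ve_1\jb t^\delta\qquad(0\le t\le T_*).
\end{equation}
Then $\|\vp(t)\|_{R+\mu/2}\le\ve_1/2$ and $\|L\vp(t)\|_{L^2}\le\ve_1\jb t^\delta/2$ on $[0,T_*]$.
\end{proposition}

In the next five lemmas we assume \eqref{boot}, and all times lie in $[0,T_*]$.

\begin{lemma}[Frequency-localized decay]\label{crude}
For $k\in\Z$,
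\[
\|P_k\vp\|_{L^2}+\|P_k\vp\|_{L^\infty}\lesssim\ve_1e^{-R|k|},\qquad\|P_k\vp\|_{L^\infty}\lesssim\ve_1\jb t^{-1/2+2\delta}e^{-\sigma|k|/2}.
\]
\end{lemma}

\begin{lemma}[Modified scattering]\label{modscat}
If $1\le T\le t\le2T$ and $T^{-\nu}\le|\xi|\le\nu\log T$, then
\[
\hat f(\xi,t)=e^{i\cf(\xi)|\hat f(\xi,T)|^2\log(t/T)}\hat f(\xi,T)+O(\ve_1T^{-1/5}).
\]
\end{lemma}

\begin{lemma}[Sharp decay]\label{sharp}
We have
\begin{equation}\label{fhat}
|\hat f(\xi,t)|\lesssim\ve_1\min\big(|\xi|^{9/20},e^{-(1+\sigma/4)|\xi|}\big).
\end{equation}
For $j\ge1$ and $p\in\{6,10\}$,
\[
\|\px^j\vp\|_{L^\infty}\lesssim_j\ve_1\jb t^{-1/2},\qquad\|\vp\vp_x\|_{L^\infty}\lesssim\ve_1^2\jb t^{-1},\qquad\|\vp\|_{W^{j,p}}\lesssim_j\ve_1\jb t^{-1/2+1/p}.
\]
\end{lemma}

\begin{lemma}[Vector field estimate]\label{weighted}
We have $\|L\vp(t)\|_{L^2}\lesssim(\ve+\ve_1^3)\jb t^\delta$.
\end{lemma}

\begin{lemma}[Propagation of analyticity]\label{analytic}
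Let $T$ be large, independently of $\ve$ and $K$, and let $d=T^{-c/2}$. If $R+\mu/2\le\rho\le R+\mu$ and $\|\vp(T)\|_\rho\le\ve_1$, then
\[
\|\vp(t)\|_{\rho-11d}\le\|\vp(T)\|_\rho+C_1\ve_1d\qquad(T\le t\le2T).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{bootstrap}]
Choose $T_0$ so that Lemma~\ref{analytic} applies for $T\ge T_0$ and
\[
\sum_{n\ge0}(2^nT_0)^{-c/2}\le\min\big(\mu/22,\,1/(4C_1)\big).
\]
Since $\|\vp_0\|_{R+2\mu}\lesssim\ve$, Lemma~\ref{local} gives $\|\vp(t)\|_{R+\mu}\le C_0\ve$ on $[0,T_0]$ for small $\ve$. Take $K\ge4C_0$ and apply Lemma~\ref{analytic} successively with $T=2^nT_0$. The total loss of radius is at most $\mu/2$, and the total increase of the norm is at most $\ve_1/4$. This proves the first bound. The second follows from Lemma~\ref{weighted} if $K$ is large and $\ve_1$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{local} and \ref{energy}, Proposition~\ref{bootstrap} and continuity, the solution of \eqref{front} is global and satisfies \eqref{boot}. Appendix~\ref{app} identifies it with the Euler solution. Lemmas~\ref{crude} and \ref{sharp} give the decay estimates.

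Fix $\xi\ne0$ and apply Lemma~\ref{modscat} on dyadic intervals. It shows first that $|\hat f(\xi,t)|$ converges to a limit $m(\xi)$ at the rate $t^{-1/5}$, and then that $\hat f(\xi,t)e^{-i\cf m^2\log t}$ converges to a limit $W(\xi)$. Dominated convergence, with \eqref{fhat}, gives \eqref{scatter}.
\end{proof}

\section{Dispersive estimates}\label{sec:disp}

This section proves Lemmas~\ref{crude}--\ref{sharp}. The Sobolev inequality, \eqref{boot} and $\hat f(0,t)=0$ give
\begin{equation}\label{fcrude}
|\hat f(\xi,t)|\lesssim\ve_1\jb t^\delta\min\big(|\xi|^{1/2},e^{-R|\xi|/2}\big),\qquad|\hat f(\xi,t)-\hat f(\eta,t)|\lesssim\ve_1\jb t^\delta|\xi-\eta|^{1/2}.
\end{equation}
For bounded times the three lemmas follow from \eqref{boot} and \eqref{fcrude}, so we take $t$ large.

\subsection{Frequency-localized decay}
\begin{proof}[Proof of Lemma~\ref{crude}]
The first bound is immediate. For $|k|\ge2$ we have $|\omega''|\approx e^{-2|k|}$ on $[k-1,k+1]$. Van der Corput's lemma therefore gives
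\[
\|P_k\vp\|_{L^\infty}\lesssim t^{-1/2}e^{|k|}\|P_kf\|_{L^1}\lesssim t^{-1/2}e^{|k|}\|P_kf\|_{L^2}^{1/2}\|xP_kf\|_{L^2}^{1/2}\lesssim\ve_1t^{-1/2+\delta}e^{-\sigma|k|/2}.
\]
For $|k|\le1$, split $f$ into dyadic pieces $f_\lambda$ with frequencies $|\xi|\approx\lambda\lesssim1$. Hardy's inequality gives $\lambda^{-1}\|f_\lambda\|_{L^2}+\|xf_\lambda\|_{L^2}\lesssim\ve_1t^\delta$. Since $|\omega''|\approx\lambda$ there, the corresponding piece of $\vp$ is $O(\ve_1t^\delta\min(t^{-1/2},\lambda^{3/2}))$. Summing in $\lambda$ costs a factor $\log t$.
\end{proof}

\subsection{Stationary phase}
Let $\mathcal I_t=\{t\omega'(\xi):t^{-2\nu}\le\xi\le2\nu\log t\}$.

\begin{lemma}\label{stationary}
If $x=t\omega'(\xi)\in\mathcal I_t$ with $\xi>0$, and $j\ge0$, then
\[
\px^j\vp(x,t)=2\Re\Big[(i\xi)^j\Big(\frac{2\pi}{t|\omega''(\xi)|}\Big)^{1/2}e^{i\pi/4}\hat f(\xi,t)e^{i(x\xi-t\omega(\xi))}\Big]+O_j(\ve_1t^{-3/4+A\nu}).
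\]
\end{lemma}

\begin{proof}
Up to an error $O(\ve_1/t)$, we have $\px^j\vp=\int e^{i\Theta}g\dd\eta$, where
\[
\Theta=x\eta-t\omega(\eta),\qquad g=(i\eta)^j\hat f(\eta,t)\chi\big(\eta/(4\log t)\big).
\]
Write $g=\sum_\pm g(\pm\xi)\chi(t^{3\nu}(\eta\mp\xi))+g_1$. On the supports of the first two terms $|\omega''|\gtrsim t^{-4\nu}$, and the usual stationary phase formula gives the main term with error $O(\ve_1t^{-1+A\nu})$.

Put $r=||\eta|-\xi|$ and $B=\ve_1t^{A\nu}$. Then
\[
\|g_1'\|_{L^2}\lesssim B,\qquad|g_1|\lesssim Br^{1/2},\qquad|\Theta'|\gtrsim t^{1-A\nu}\min(r,1),\qquad|\Theta''|\lesssim t.
\]
The region $r\le t^{-1/2}$ contributes $O(Bt^{-3/4})$. On its complement we integrate by parts once. The boundary terms, $\int|g_1'|/|\Theta'|$ and $\int|g_1||\Theta''|/|\Theta'|^2$ are all $O(Bt^{-3/4+A\nu})$.
\end{proof}

\subsection{Modified scattering}
\begin{proof}[Proof of Lemma~\ref{modscat}]
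Since $\vp$ is real, we may take $\xi>0$. We test against the wave packet
\[
\pf(x,t)=T^{1/2}\int e^{i(x\eta-t\omega(\eta))}\chi\big(T^{1/2}(\eta-\xi)\big)\dd\eta=e^{i(x\xi-t\omega(\xi))}\mathcal K\Big(\frac{x-t\omega'(\xi)}{T^{1/2}}\Big).
\]
The derivatives of $\omega$ are bounded, so $\mathcal K$ is bounded in the Schwartz class uniformly in $t\in[T,2T]$ and $\xi$. Let $\gamma(t)=\frac1{2\pi}\int\vp\bar\pf\dd x$. By \eqref{fcrude}, $\gamma=\hat f(\xi,t)+O(\ve_1T^{-1/4+\delta})$. We have $\|\pf\|_{L^1}\lesssim T^{1/2}$ and $\|\pf_x-i\xi\pf\|_{L^1}\lesssim1$. Thus \eqref{Nn} and Lemma~\ref{crude} give
\[
\dot\gamma=\frac1{2\pi}\int\px N(\vp)\,\bar\pf\dd x=\frac{i\xi}{2\pi}\int N_3(\vp)\,\bar\pf\dd x+O(\ve_1T^{-5/4}).
\]

The packet is negligible, to any power of $T$, outside $|x-t\omega'(\xi)|\le T^{1/2+\nu}$. On twice this interval we can write $x=t\omega'(\xi_x)\in\mathcal I_t$ with $|\xi_x-\xi|\lesssim T^{-1/2+A\nu}$. Set
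\[
\vartheta(x)=x\xi_x-t\omega(\xi_x),\qquad a=\Big(\frac{2\pi}{t|\omega''(\xi)|}\Big)^{1/2}e^{i\pi/4}\hat f(\xi,t),
\]
so that $\vartheta'=\xi_x$. For $|z|\le T^\nu$ and $j=0,1$, Lemma~\ref{stationary} and \eqref{fcrude} give
\[
\px^j\vp(x-z)=2\Re\big[(i\xi)^jae^{i\vartheta(x)-i\xi z}\big]+O(\ve_1T^{-3/4+A\nu}).
\]
The kernel of $N_3$ has exponential tails and $\nf$ is real and even. Hence, on the packet,
\[
N_3(\vp)=3\nf(\xi,\xi,-\xi)|a|^2\vp+2\Re\big[\nf(\xi,\xi,\xi)a^3e^{3i\vartheta}\big]+O(\ve_1T^{-7/4+A\nu}).
\]
The functions $e^{\pm3i\vartheta}\bar\pf$ are $e^{2i\xi x}$ or $e^{-4i\xi x}$ times a factor whose derivative is $O(T^{-1/2+A\nu})$. After one integration by parts, the third harmonics contribute $O(\ve_1T^{-3/2+A\nu})$. By \eqref{symbol}, $6\pi\xi\,\nf(\xi,\xi,-\xi)/|\omega''(\xi)|=\cf(\xi)$, so
\[
\dot\gamma=\frac{i\cf(\xi)}t|\hat f(\xi,t)|^2\gamma+O(\ve_1T^{-5/4+A\nu}).
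\]
The coefficient is purely imaginary. Therefore $|\gamma|$, and hence $|\hat f(\xi,t)|$, varies by $O(\ve_1T^{-1/4+A\nu})$ on $[T,2T]$. Since $|\cf(\xi)|\lesssim T^{A\nu}$, we may replace $|\hat f(\xi,t)|$ by $|\hat f(\xi,T)|$ in the coefficient and integrate.
\end{proof}

\subsection{Sharp decay}
\begin{proof}[Proof of Lemma~\ref{sharp}]
Let $T_\xi=\max(|\xi|^{-1/\nu},e^{|\xi|/\nu})$. Use \eqref{fcrude} up to the time $T_\xi$ and Lemma~\ref{modscat} on dyadic intervals afterwards. This gives
\[
|\hat f(\xi,t)|\lesssim\ve_1T_\xi^\delta\min\big(|\xi|^{1/2},e^{-R|\xi|/2}\big)+\ve_1T_\xi^{-1/5},
\]
which implies \eqref{fhat} because $\delta/\nu\le\sigma/4$.

For $x=t\omega'(\xi)\in\mathcal I_t$, Lemma~\ref{stationary} now yields
\[
|\px^j\vp(x)|\lesssim\ve_1t^{-1/2}\xi^{j-1/20}e^{-\sigma\xi/5}+\ve_1t^{-2/3}\qquad(j\ge0).
\]
This gives the three required bounds on $\mathcal I_t$. For the $L^p$-bound we use $|\mathrm{d}x|=t|\omega''(\xi)|\dd\xi$ and $|\mathcal I_t|\le t$.

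Outside $\mathcal I_t$, write $\vp=\vp^{\rm lo}+\vp^{\rm mid}+\vp^{\rm hi}$, where $\vp^{\rm lo}=\chi(t^\nu D)\vp$ and $\vp^{\rm hi}=\sum_{|k|>\nu\log t}P_k\vp$. On the spectrum of $\vp^{\rm mid}$ we have $|x/t-\omega'(\eta)|\gtrsim t^{-2\nu}$, and one integration by parts gives $|\px^j\vp^{\rm mid}|\lesssim\ve_1t^{-1+A\nu}$. By Lemma~\ref{crude} and \eqref{fcrude},
\[
\|\px^j\vp^{\rm hi}\|_{L^\infty}\lesssim\ve_1t^{-1/2+2\delta-\sigma\nu/3},\qquad
\|\px^j\vp^{\rm lo}\|_{L^\infty}\lesssim\ve_1t^{-1/2+2\delta-j\nu},\qquad
\|\vp^{\rm lo}\|_{L^2}\lesssim\ve_1t^{\delta-\nu}.
\]
Thus $\vp-\vp^{\rm lo}$ and $\px^j\vp$, $j\ge1$, are $O(\ve_1t^{-1/2-2\delta})$ outside $\mathcal I_t$, while $\vp=O(\ve_1t^{-1/2+2\delta})$. This proves the pointwise bounds. Interpolating each piece between $L^2$ and $L^\infty$ proves the $L^p$-bounds; for $\vp^{\rm lo}$, the factor $t^{-2\nu/p}$ absorbs the powers of $t^\delta$.
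\end{proof}

\section{Vector field estimate}\label{sec:vector}

\begin{proof}[Proof of Lemma~\ref{weighted}]
The operator $L$ commutes with $\mathcal P=\partial_t+i\omega(D)$, and $\px N=N'\vp_x$, where $N'=N'(\vp)$. Hence
\[
\mathcal PL\vp-N'\px L\vp=[x,N']\vp_x-N'\vp+t[N',\omega'(D)]\vp_x .
\]
By \eqref{division}, the cubic part of $[N',\omega'(D)]\vp_x$ has the symbol $6i\nf^2\Phi$. Let $\Cc=M_{6\nf^2}$, and write $\Cc(\vp)=\Cc(\vp,\vp,\vp)$. The cubic part of $\mathcal P\Cc(\vp)$ has the symbol $-6i\nf^2\Phi$. Therefore $Z=L\vp+t\,\Cc(\vp)$ satisfies $\mathcal PZ=N'Z_x+F$, with
\[
F=[x,N']\vp_x-N'\vp+\Cc(\vp)+t\Big([N'-N_3',\omega'(D)]\vp_x+3\Cc(\vp,\vp,\px N)-N'\px\Cc(\vp)\Big).
\]

Each of $s\coth s$ and $s\tanh s$ is $1+s^2$ times an $H^1$-function, and such a function is the Fourier transform of an $L^1$-function. It follows from \eqref{symbol} that
\[
\|\Cc(u_1,u_2,u_3)\|_{W^{j,p}}\lesssim\prod\|u_i\|_{W^{j+4,p_i}},\qquad\sum1/p_i=1/p .
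\]
The kernel of $\omega'(D)$ is integrable. From \eqref{Nn}, \eqref{Nprimeest} and Lemma~\ref{sharp} we obtain
\[
\|t\,\Cc(\vp)\|_{L^2}\lesssim\ve_1^3,\qquad\|F\|_{L^2}\lesssim\|\vp\|_{W^{6,6}}^3+t\|\vp\|_{W^{6,10}}^5\lesssim\ve_1^3\jb t^{-1}.
\]
Lemmas~\ref{energy} and \ref{sharp} and Gr\"onwall's inequality give $\|Z(t)\|_{L^2}\lesssim(\ve+\ve_1^3\log(2+t))\jb t^{C\ve_1^2}$. This proves the lemma once $C\ve_1^2\le\delta/2$.
\end{proof}

\section{Propagation of analyticity}\label{sec:analytic}

This section proves Lemma~\ref{analytic}. We fix $T$ large and let $T\le t\le2T$. The notation $B\lessapprox T^{-a}$ means $B\lesssim\ve_1T^{-a+A\sigma}$. We use a deep strip, a shallow strip and a strip that contains both:
\[
S_1=S[R-10\mu,R+10\mu],\qquad S_0=S[\sigma-10\mu,\sigma+10\mu],\qquad S=S[\sigma-10\mu,R+10\mu].
\]
Interpolating between the two bounds in Lemma~\ref{crude}, we get
\begin{equation}\label{sums}
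\sum_ke^{3\sigma|k|}\|P_k\vp\|_{L^\infty}\lessapprox T^{-1/2},\qquad\sum_ke^{(1+3\sigma)|k|}\|P_k\vp\|_{L^\infty}\lessapprox T^{-1/4}.
\end{equation}
Then \eqref{Nn}, used on horizontal lines, and \eqref{depth} give
\begin{equation}\label{sumsN}
\sum_ke^{2\sigma|k|}\|P_k\px N\|_{L^\infty}\lessapprox T^{-3/2},\qquad\sum_ke^{(1+2\sigma)|k|}\|P_k\px N\|_{L^\infty}\lessapprox T^{-3/4}.
\end{equation}

\subsection{The complex characteristics}
Take $h_*=2-\sigma$ in Proposition~\ref{complex}. For $x\in S_1$, formula \eqref{defNc} involves $\vp$ only at depths near $2\sigma$. It thus defines $\Nc$ on all of $S_1$, including the depths greater than $R$. Set
\[
g=iq(D)\vp,\qquad U=-\Nc_y,\qquad Q=\Nc_x,\qquad\Dc_0=\partial_t-iy\partial_y,\qquad\Dc=\Dc_0+U\px+(g+Q)\partial_y .
\]
At points of $S_1$ of depth at most $R-\mu/2$, equation \eqref{front} reads $\vp_t=-i\vp+g+\px[\Nc(x,\vp)]$. This says that the graph $y=\vp(x,t)$ is invariant under the vector field $\Dc$. We write $U_m=-\partial_y\Nc_m$ and $Q_m=\px\Nc_m$.

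We say that $F=\sum_{n\ge0}y^nM_{s_n}(\vp,\dots,\vp)$ has \emph{type} $m$ if it is $m$-linear in $\vp$ and, for every $a>0$, there is $C$ such that
\[
|\partial^\gamma s_n(\eta)|\le C^{n+1}\exp\Big(-2\sum\eta_i+a\sum|\eta_i|\Big),\qquad|\gamma|\le5 .
\]
Types are preserved by $\px$ and $\partial_y$, and they add under multiplication. By \eqref{Nc123} and the inequality $|\eta|^n/n!\le a^{-n}e^{a|\eta|}$, the function $g$ has type $1$ and $\Nc_m$ has type $m$ for $m\le3$. We need only finitely many such functions. We fix $a=\mu$ and decrease $y_0$ so that all their series converge for $|y|\le2y_0$. The estimates below are uniform in $|y|\le y_0$.

On $S_1$, a block of a function of type $m$ has weight at most
\begin{equation}\label{typeweight}
\exp\Big(\sigma\sum j_i+11\mu\sum|j_i|\Big).
\end{equation}
Thus \eqref{block} and \eqref{sums} give
\begin{equation}\label{typeest}
\|F\|_{L^\infty(S_1)}\lessapprox T^{-m/2},\qquad\|F\|_{L^2(S_1)}\lessapprox T^{-(m-1)/2}.
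\end{equation}
By \eqref{defNc}, the remainder $\Nc-\sum_{i<m}\Nc_i$ and its derivatives also satisfy \eqref{typeest}, for $m\le4$. On the whole strip $S$, the weights of a function of type $1$ are at most $e^{2|j|}$. Its norms in $L^2(S)$ and $L^\infty(S)$ are therefore $O(\ve_1)$.

\subsection{The first normal form}
If $\vp$ evolved linearly, $\Dc_0$ would multiply the symbol of $y^nM_s(\vp,\dots,\vp)$ by $-i(n+\sum\omega(\eta_i))$. Accordingly, we define
\[
G=\sum_{n=2,4,\dots}\frac{y^n}{n!}\,\frac{D^{n-1}q(D)}{i(\omega(D)+n-1)}\vp,\qquad\alpha_1=-G_y,\qquad\beta_1=G_x .
\]
Since $q/(1+\omega)=e^{-2\xi}$, these functions have type $1$. The coefficient of $y^2$ in $G$ is $G_2=De^{-2D}\vp/(2i)$. The sums $U_1+\Dc_0\alpha_1$ and $Q_1+(\Dc_0+i)\beta_1$ are obtained from $\alpha_1$ and $\beta_1$ by replacing $\vp$ with $\px N$. By \eqref{sumsN},
\begin{equation}\label{first}
|U_1+\Dc_0\alpha_1|+|Q_1+(\Dc_0+i)\beta_1|\lessapprox T^{-3/2}\qquad\text{on }S_1 .
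\end{equation}
With $\Dc_1=U_1\px+(g+Q_1)\partial_y$, the quadratic terms that remain after this step are
\[
U^*=U_2+\Dc_1\alpha_1,\qquad Q^*=Q_2+\Dc_1\beta_1-g_x\alpha_1 .
\]
Both have type $2$. The function $U^*$ is even in $y$ and $Q^*$ is odd. At $y=0$,
\begin{equation}\label{resonant}
U^*=-\partial_y\Nc_2-2gG_2,\qquad\partial_yQ^*=-\px U^* .
\end{equation}
In particular, $U^*(x,0)$ has a real symbol.

\subsection{The second normal form}
We remove only the interactions with frequencies in
\[
\Gc=\big\{(j,k)\in\Z^2:\min(j,k)\ge-\sigma\log T-\tfrac12\max(j,k,0)\big\}.
\]
On this set,
\begin{equation}\label{onG}
\max(j,k,0)\le2(j+k)+4\sigma\log T .
\end{equation}
Let $U_n^*$ and $Q_n^*$ be the symmetric symbols of the coefficients of $y^n$ in $U^*$ and $Q^*$. For even $n$, put
\[
r_0=\frac{1-\chi(T^\sigma(\eta_1+\eta_2))}{i(\omega(\eta_1)+\omega(\eta_2))},\qquad r_n=\frac1{i(\omega(\eta_1)+\omega(\eta_2)+n)}\quad(n\ge2),
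\]
and define
\[
\alpha_2=\sum_{n\text{ even}}\sum_{(j,k)\in\Gc}y^nM_{r_nU_n^*}(P_j\vp,P_k\vp),\qquad
\beta_2=\sum_{n\text{ odd}}\sum_{(j,k)\in\Gc}y^nM_{r_{n-1}Q_n^*}(P_j\vp,P_k\vp).
\]

\begin{lemma}\label{second}
The functions $\alpha_2,\beta_2$ and their first derivatives in $x,y$ are $\lessapprox T^{-3/4}$ in $L^\infty(S)$ and $\lessapprox T^{-1/2}$ in $L^2(S)$. Moreover, there is a function $V(x,t)$, real for real $x$ and with spectrum in $[-1,1]$, such that $|V_x|\lesssim\ve_1T^{-1-c}$ for $|\Im x|\le3$ and
\begin{equation}\label{secondeq}
|U^*+\Dc_0\alpha_2-V|+|Q^*+(\Dc_0+i)\beta_2|\lesssim\ve_1T^{-1-c}\qquad\text{on }S_1 .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{The divisors.} Let $\kappa=\max(-j,-k,0)$. The derivatives of $1+\omega$ are bounded by multiples of $1+\omega$. For $n\ge2$, it follows that $r_n$ has size $e^{2\kappa}$ on the block $(j,k)$, uniformly in $n$. The identity
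\[
\omega(\eta_1)+\omega(\eta_2)=\frac{\sinh(\eta_1+\eta_2)}{\cosh\eta_1\cosh\eta_2}
\]
shows that $r_0$ has size $T^{A\sigma}e^{|j|+|k|-|j+k|}\le T^{A\sigma}e^{2\kappa}$. On $\Gc$ we have $2\kappa\le2\sigma\log T+\max(j,k,0)$. Thus the symbols of $\alpha_2$, $\beta_2$ and their first derivatives have size
\begin{equation}\label{size2}
T^{A\sigma}\exp\big(\max(j,k,0)-2(j+k)+\mu(|j|+|k|)\big).
\end{equation}
By \eqref{onG}, $j+k\ge-2\sigma\log T$. At every depth in $S$, the weight is therefore at most
\[
T^{A\sigma}\exp\big(\max(j,k,0)+2\sigma(|j|+|k|)\big).
\]
The $L^\infty$-bound follows from \eqref{sums}. For the $L^2$-bound, put the factor with the larger index in $L^2$. By \eqref{sums} and \eqref{sumsN}, the terms of $\Dc_0\alpha_2$ and $\Dc_0\beta_2$ that contain $\px N$ are $\lessapprox T^{-5/4}$.

\textbf{Blocks outside $\Gc$.} Suppose that $(j,k)\notin\Gc$ and $k\le j$. Then $k<-\sigma\log T$ and $|j|\le2|k|$. By \eqref{typeweight} and Lemma~\ref{crude}, this block of $U^*$ or $Q^*$ is bounded on $S_1$ by a multiple of
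\[
\ve_1^2T^{-1+4\delta}\exp\big(\tfrac12\sigma|j|-\tfrac32\sigma|k|+33\mu|k|\big)\le\ve_1^2T^{-1+4\delta}e^{-\sigma|k|/3}.
\]
The sum of these blocks is $O(\ve_1^2T^{-1+4\delta-\sigma^2/4})=O(\ve_1T^{-1-c})$.

\textbf{The resonant part.} Write $\eta=\eta_1+\eta_2$. By \eqref{resonant}, the terms that remain in $U^*+\Dc_0\alpha_2$ and $Q^*+(\Dc_0+i)\beta_2$ are $\tilde V$ and $-y\tilde V_x$, where
\[
\tilde V=\chi(T^\sigma D)M_v(\vp,\vp),\qquad v=U_0^*\sum_{(j,k)\in\Gc}\chi(\eta_1-j)\chi(\eta_2-k).
\]
The symbol $v$ is real and symmetric. On the real line, the complex conjugate of $\tilde V$ is therefore obtained by replacing $v$ with $v(-\eta_2,-\eta_1)=v(\eta_1-\eta,\eta_2-\eta)$. Hence $\Im\tilde V=D\chi(T^\sigma D)M_{v_1}(\vp,\vp)$, with
\[
v_1=\frac1{2i}\int_0^1(\partial_1v+\partial_2v)(\eta_1-s\eta,\eta_2-s\eta)\dd s .
\]
Only blocks with $|j+k|\le2$ contribute, and on them $v$ and $v_1$ have size $e^{2\mu|j|}$. The kernel of $D\chi(T^\sigma D)$ has $L^1$-norm $O(T^{-\sigma})$. Lemma~\ref{crude} gives
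\[
\|\Im\tilde V\|_{L^\infty}+\|\tilde V_x\|_{L^\infty}\lesssim\ve_1^2T^{-1+4\delta-\sigma}.
\]
Let $V$ be the entire extension of $\Re\tilde V$. Since the spectra lie in $[-1,1]$, the functions $\tilde V-V$, $\tilde V_x$ and $V_x$ obey the same bound for $|\Im x|\le3$. This proves \eqref{secondeq}.
\end{proof}

\subsection{The transformed front}
Let $\alpha=\alpha_1+\alpha_2$ and $\beta=\beta_1+\beta_2$, and introduce the coordinates
\[
X=x+\alpha(x,y,t),\qquad Y=y+\beta(x,y,t).
\]
On $S_1$ we have $|\alpha|+|\beta|\lessapprox T^{-1/2}$, and $\beta(x,0,t)=0$. By the contraction principle, this map has a holomorphic inverse on $S_1'\times\{|Y|\le y_0/2\}$, where $S_1'=S[R-8\mu,R+8\mu]$. The inverse also moves points by $\lessapprox T^{-1/2}$, and it maps $Y=0$ to $y=0$. Define $\Rc_1$ and $\Rc_2$ on this domain by
\[
\Dc X=V(X)+\Rc_1(X,Y),\qquad\Dc Y=-iY+g(X)+\Rc_2(X,Y).
\]
Expanding, we have
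\begin{align*}
\Rc_1={}&[U^*+\Dc_0\alpha_2-V(X)]+[U_1+\Dc_0\alpha_1]+[U-U_1-U_2]\\
&+(\Dc-\Dc_0-\Dc_1)\alpha_1+(\Dc-\Dc_0)\alpha_2,\\
\Rc_2={}&[Q^*+(\Dc_0+i)\beta_2]+[Q_1+(\Dc_0+i)\beta_1]+[Q-Q_1-Q_2]\\
&+(\Dc-\Dc_0-\Dc_1)\beta_1+(\Dc-\Dc_0)\beta_2-[g(X)-g(x)-g_x\alpha_1].
\end{align*}
Lemma~\ref{second} bounds the first bracket in each formula. By \eqref{typeest}, \eqref{first} and the same lemma, all the other terms are $\lessapprox T^{-5/4}$. Thus
\begin{equation}\label{Rest}
|\Rc_1|+|\Rc_2|\lesssim\ve_1T^{-1-c}\qquad\text{on }S_1'\times\{|Y|\le y_0/2\}.
\end{equation}

Set $a(x)=\alpha(x,\vp(x))$ and $b(x)=\beta(x,\vp(x))$. These functions are $O(\ve_1)$ in $L^2\cap L^\infty$ on $S[\sigma-10\mu,R]$. By Lemma~\ref{graph}, with $\mu/4$ in place of $d$, the image of the front is a graph $Y=u(X,t)$ over $S[\sigma-9\mu,R-\mu]$. The function $u$ is $O(\ve_1)$ in $L^2\cap L^\infty$ there. On the deep strip, $|b|\lesssim T^{-1/2+A\sigma}|\vp|$, so \eqref{graph1} gives
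\begin{equation}\label{close}
\|u-\vp\|_{L^2(S[R-8\mu,R-\mu])}\lessapprox T^{-1/2}.
\end{equation}
The new graph is invariant under $\Dc$. Renaming $X$ as $x$ and using $g=iq(D)\vp$, we obtain on $S[R-8\mu,R-\mu]$
\begin{gather}
u_t+i\omega(D)u+Vu_x=F+\big[\Rc_2(x,u)-\Rc_2(x,0)\big]-\Rc_1(x,u)u_x,\label{ueq}\\
F=\Rc_2(\cdot,0)+iq(D)(\vp-u).\notag
\end{gather}

\subsection{The forcing term}
Let $k_0=\lfloor\nu\log T\rfloor$.

\begin{lemma}\label{forcing}
We have $\sum_{k\ge k_0}e^{(R+\mu)k}\|P_kF\|_{L^2}\lesssim\ve_1T^{-1-c}$.
\end{lemma}

\begin{proof}
\textbf{Trilinear terms.} For a block $(j_1,j_2,j_3)$, let $J=\max|j_i|$. The block contributes to $O(1)$ values of $k$, and it contributes to some $k\ge k_0$ only if $J\ge k_0/3-2$. Put a factor with $|j_i|=J$ in $L^2$ and the other two in $L^\infty$. By Lemma~\ref{crude}, the product of these norms is $O(\ve_1^3T^{-1+4\delta}e^{-2J})$. Therefore, if $\Gamma$ is a sum of trilinear blocks in $\vp$ whose weights at depth $h$ are at most $T^{A\sigma}e^{8J/5}$, then
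\begin{equation}\label{trilinear}
\sum_{k\ge k_0}e^{hk}\|P_k\Gamma\|_{L^2}\lesssim\ve_1T^{-1+A\sigma-\nu/10}\le\ve_1T^{-1-c}.
\end{equation}

\textbf{Estimate of $\Rc_2(\cdot,0)$.} At $y=0$ we have $Q_1=Q_2=0$, $X=x+\alpha_2$ and $\Dc Y=(g+Q)(1+\partial_y\beta_2)$. Taylor's formula, \eqref{typeest} and Lemma~\ref{second}, with local suprema estimated as in Lemma~\ref{graph}, give
\[
\|\Rc_2(\cdot,0)-\Gamma\|_{L^2(S_1')}\lessapprox T^{-3/2},\qquad\Gamma=\big(Q_3+g\,\partial_y\beta_2-g_x\alpha_2\big)\big|_{y=0}.
\]
The error is acceptable by \eqref{depth} at depth $R+2\mu$. By \eqref{size2}, the weights of $\Gamma$ at depth $R+\mu$ are at most $T^{A\sigma}e^{(1+4\sigma)J}$, so \eqref{trilinear} applies.

\textbf{Estimate of $q(D)(\vp-u)$.} The symbol $q$ has size $e^{-2k}$ on the $k$th block. It therefore suffices to bound $\sum_{k\ge k_0}e^{(\sigma+\mu)k}\|P_k(u-\vp)\|_{L^2}$, which involves only the shallow strip $S_0$. On that strip $|\vp|\lessapprox T^{-1/2}$. Since $\alpha_1$ and $\beta_2$ are divisible by $y$, and $\beta_1$ by $y^2$,
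\[
\|a\|_{L^\infty(S_0)}+\|a\|_{L^2(S_0)}\lessapprox T^{-1/2},\qquad\|b\|_{L^2(S_0)}\lessapprox T^{-1}.
\]
Apply \eqref{graph2} and keep the lowest power of $y$ in each of $\alpha_1,\beta_1,\alpha_2,\beta_2$. Up to an error that is $\lessapprox T^{-3/2}$ in $L^2$ at depth $\sigma+2\mu$,
\[
u-\vp=\px(G_2\vp^2)+\partial_y\beta_2(x,0)\,\vp-\alpha_2(x,0)\,\vp_x .
\]
By \eqref{onG} and \eqref{size2}, the last two terms have weights at most $T^{A\sigma}e^{4\sigma J}$ at depth $\sigma+\mu$, so \eqref{trilinear} applies to them.

In $\px(G_2\vp^2)$, let $l$ be the index of the factor in $G_2$, let $j_1,j_2$ be the other two indices, and put $m=\max(|j_1|,|j_2|)$. The weight at depth $\sigma+\mu$ is at most
\[
\exp\big(-2l+\sigma(l+j_1+j_2)+4\mu J\big).
\]
If $l\ge-3m/4$, this is at most $e^{8J/5}$, and \eqref{trilinear} applies again. If $l<-3m/4$, then $J\le4|l|/3$, and we put the factor with index $l$ in $L^2$. By Lemma~\ref{crude} and $R=2+\sigma$, the block is bounded by a multiple of
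\[
\ve_1^3T^{-1+4\delta}\exp\big(-2\sigma|l|+\sigma m+4\mu J\big)\le\ve_1^3T^{-1+4\delta}e^{-2\sigma J/5}.
\]
The sum over $J\ge k_0/3-2$ is $O(\ve_1^3T^{-1+4\delta-\sigma\nu/10})=O(\ve_1T^{-1-c})$.
\end{proof}

\subsection{The analytic energy estimate}
\begin{proof}[Proof of Lemma~\ref{analytic}]
\textbf{Low frequencies.} Use Lemma~\ref{modscat} for $T^{-\nu}\le|\xi|\le k_0$ and \eqref{fcrude} for $|\xi|\le T^{-\nu}$. By Plancherel's theorem,
\begin{equation}\label{low}
\sum_{|k|<k_0}e^{\rho|k|}\big(\|P_k\vp(t)\|_{L^2}-\|P_k\vp(T)\|_{L^2}\big)\le C\ve_1(T^{3\nu-1/5}+T^{\delta-\nu})\lesssim\ve_1d .
\end{equation}

\textbf{The initial time.} At time $T$, the function $\vp$ is $O(\ve_1)$ in $L^2\cap L^\infty$ up to depth $\rho$. Apply Lemma~\ref{graph} on $S[R-8\mu,\rho]$ with $d=T^{-c/2}$. It shows that $u(T)$ extends to depth $\rho-4d$, where it differs from $\vp(T)$ by $\lessapprox T^{-1/2}$ in $L^2$. By \eqref{depth},
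\begin{equation}\label{initial}
\sum_{k\ge0}e^{(\rho-5d)k}\|P_k(u-\vp)(T)\|_{L^2}\lesssim\ve_1d .
\end{equation}

\textbf{High frequencies.} Let $h=R-4\mu$. For a large integer $M$, define
\[
w_k(t)=\exp\Big(hk+d\big(2-\tfrac tT\big)k_++(\rho-6d-h)\min(k_+,M)\Big),\qquad E(t)=\sum_{k\ge k_0}w_k\|P_ku\|_{L^2}.
\]
Since $u$ is in $L^2$ at the depths $h\pm2\mu$, the sum $\sum_{k\in\Z}\jb kw_k\|P_ku\|_{L^2}$ is finite and continuous in $t$. All the constants below are independent of $M$. For $k\ge0$ we have $w_k\le e^{\rho k}$. Using \eqref{low} and \eqref{close} for $0\le k<k_0$, and \eqref{depth} at depth $h-\mu$ for $k<0$, we get
\begin{equation}\label{lowu}
\sum_{k<k_0}w_k\|P_ku\|_{L^2}\lesssim\ve_1,\qquad\sum_{k<k_0}\jb kw_k\|P_ku\|_{L^2}\lesssim\ve_1\log T .
\end{equation}

The functions $k_+$ and $\min(k_+,M)$ are subadditive. Hence $w_l\lesssim w_jw_k$ when $|l-j-k|\le2$, and $\sum w_k\|P_k\cdot\|_{L^2}$ is an algebra norm up to a constant. Expand $\Rc_i=\sum_n\Rc_{i,n}(x)Y^n$. By \eqref{Rest}, Cauchy's inequality and \eqref{depth} at the depths $R\pm8\mu$,
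\[
\sum_kw_k\|P_k\Rc_{i,n}\|_{L^\infty}\lesssim(2/y_0)^nT^{-1-c}.
\]
As long as $E$ is below a small constant independent of $\ve_1$, we can use \eqref{lowu} to sum the power series in $u$. This gives
\[
\sum_kw_k\big\|P_k\big[\Rc_2(x,u)-\Rc_2(x,0)-\Rc_1(x,u)u_x\big]\big\|_{L^2}\lesssim T^{-1-c}\sum_k\jb kw_k\|P_ku\|_{L^2}.
\]

Apply $P_k$ to \eqref{ueq}. This gives an identity between entire functions, which we pair with $P_ku$ on the real line. The operator $i\omega(D)$ is skew-adjoint. Since $V$ is real with spectrum in $[-1,1]$, and $\|[P_k,V]\|_{L^2\to L^2}\lesssim\|V_x\|_{L^\infty}$,
\[
\big|\Re\langle P_k(Vu_x),P_ku\rangle\big|\lesssim T^{-1-c}\jb k\|P_ku\|_{L^2}\sum_{|j-k|\le3}\|P_ju\|_{L^2}.
\]
Together with Lemma~\ref{forcing} and \eqref{lowu}, these estimates give, in integrated form,
\[
\dot E\le\big(CT^{-1-c}-T^{-1-c/2}\big)\sum_{k\ge k_0}kw_k\|P_ku\|_{L^2}+C\ve_1T^{-1-c}\log T .
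\]
The first term is nonpositive for large $T$. By \eqref{initial}, $E(T)\lesssim\ve_1$. A continuity argument shows that $E$ stays small and that $E(t)\le E(T)+C\ve_1d$. Letting $M\to\infty$ and using \eqref{initial} again, we obtain
\begin{equation}\label{high}
\sum_{k\ge k_0}e^{(\rho-6d)k}\|P_ku(t)\|_{L^2}\le\sum_{k\ge k_0}e^{\rho k}\|P_k\vp(T)\|_{L^2}+C\ve_1d .
\end{equation}

\textbf{Return to $\vp$.} By \eqref{lowu} and \eqref{high}, $u(t)$ extends to $S[h,\rho-6d]$ and is $O(\ve_1)$ in $L^2\cap L^\infty$ there. Apply Lemma~\ref{graph} to $u(t)$ and the inverse change of coordinates. The resulting function agrees with $\vp(t)$ at depths near $R-3\mu$, so it continues $\vp(t)$ to depth $\rho-10d$. As in \eqref{initial},
\[
\sum_{k\ge0}e^{(\rho-11d)k}\|P_k(\vp-u)(t)\|_{L^2}\lesssim\ve_1d .
\]
Since $\vp$ is real, $\|P_{-k}\vp\|_{L^2}=\|P_k\vp\|_{L^2}$. Combining the last estimate with \eqref{low} and \eqref{high} proves the lemma, and with it Theorem~\ref{main}.
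\end{proof}

\appendix
\section{Contour dynamics in the channel}\label{app}

Let $g_\pm(z,s)=\log\big(\cosh\frac{\pi z}2\pm\cos\frac{\pi s}2\big)$. The Dirichlet Green's function of the Laplacian in the channel is
\[
\mathsf G(x-x';y,y')=\frac1{4\pi}\big[g_-(x-x',y-y')-g_+(x-x',y+y')\big].
\]
Subtracting the flat front from \eqref{ansatz}, we find that
\begin{equation}\label{stream}
\psi(x,y)=-\frac{y|y|}2+2\int_\R\int_0^{\vp(x-z)}\mathsf G(z;y,y')\dd y'\dd z .
\end{equation}
We have $g_\pm(z,s)=g_\pm(z,0)+\ell_\pm(z,s)$, and convolution with $2\mathsf G(z;0,0)$ has the symbol $-\tanh\xi/\xi$. Carrying out the $y'$-integral gives
\[
\psi=-\frac{y|y|}2-\frac{\tanh D}D\vp+\frac1{2\pi}\sum_\pm\int_\R\big[E_\pm(z,y)-E_\pm(z,y\pm\vp(x-z))\big]\dd z .
\]
Applying \eqref{classical} with $\xi=0$ to $\partial_s\ell_\pm$, we get for real $|s|<2$
\[
\int_\R\ell_-\dd z=2\pi|s|-\frac{\pi s^2}2,\qquad\int_\R\ell_+\dd z=-\frac{\pi s^2}2 .
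\]
Hence $\frac1{2\pi}\sum_\pm\int_\R E_\pm(z,y)\dd z=y|y|/2-y^3/6$, and
\[
\psi(x,\vp(x))=-\frac{\tanh D}D\vp+N(\vp).
\]
The vorticity \eqref{ansatz} is a weak solution of \eqref{euler} exactly when the front moves with the fluid, that is, when $\vp_t=\psi_x+\psi_y\vp_x=\px[\psi(x,\vp)]$. This is \eqref{front}. Weak solutions with bounded vorticity and the given flux are unique; see \cite{Yud63}, and \cite[Section 2]{GL26} for the infinite channel. A solution of \eqref{front} therefore describes the Euler solution.

Finally, $|\nabla\mathsf G|\lesssim e^{-|z|}(z^2+(y-y')^2)^{-1/2}$, so \eqref{stream} gives
\begin{equation}\label{velocity}
\|\ub-(|y|,0)\|_{L^\infty}\lesssim\|\vp\|_{L^\infty}\log\big(2/\|\vp\|_{L^\infty}\big).
\end{equation}

\end{document}
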